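# The conformal spectrum of the critical XXZ chain and of affine Temperley–Lieb modules

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the entire low-lying spectrum of the spin-½ XXZ chain converges, with multiplicities, to that of the compactified free boson. This holds for every anisotropy $-1<\Delta\le1$, including the Heisenberg antiferromagnet, and for every complex twist. We deduce the scaling limit of the six-vertex partition function on the torus and the predicted conformal spectra of affine Temperley–Lieb modules. No hypothesis on the location of Bethe roots is made.

## 1. Results

Ikhlef [1] relates his category of affine Temperley–Lieb modules to conformal field theory through the scaling formula $[\lambda,\bar\lambda]\to\bigoplus_{r\ge1}(K_{r,\lambda},K_{r,\bar\lambda})$. This formula rests on the predicted finite-size spectrum of the twisted XXZ chain [2–4]. We prove that prediction.

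### Setting

Fix $\gamma\in[0,\pi)$ and $\phi\in\mathbb C$. Formulas at $\gamma=0$ are understood as limits. On $(\mathbb C^2)^{\otimes N}$ let

$$H=-\sum_{j=1}^N\Big(\sigma_j^+\sigma_{j+1}^-+\sigma_j^-\sigma_{j+1}^+-\tfrac{\cos\gamma}2\,\sigma_j^z\sigma_{j+1}^z\Big),\qquad \sigma_{N+1}^\pm=e^{\pm2i\phi}\sigma_1^\pm,\quad \sigma^z_{N+1}=\sigma^z_1 .$$

This is the XXZ chain with $\Delta=\cos\gamma$. Put $s(z)=\sinh(\gamma z)/\sin\gamma$. Let $R(z)$ be the six-vertex matrix with weights $a=-is(z+\frac i2)$, $b=is(z-\frac i2)$, $c=1$. Define

$$T(z)=\operatorname{tr}_0\big(e^{i\phi\sigma_0^z}R_{0N}(z)\cdots R_{01}(z)\big),\qquad t(z)=T(z)/\kappa(z)^N,$$

$$\log\kappa(z)=\int_{\mathbb R}\rho(z-\lambda)\log(1+s(\lambda)^2)\,d\lambda,\qquad \rho(\lambda)=\frac1{2\cosh\pi\lambda},$$

where $\kappa$ is continued analytically from the real line. The operators $t(z)$, $H$ and $S^z=\frac12\sum\sigma^z_j$ commute, and $U=t(i/2)$ is the twisted translation. Set

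$$g=1-\frac\gamma\pi,\qquad v_F=\frac{\pi\sin\gamma}\gamma,\qquad e_\infty=\frac{\cos\gamma}2-\int_{\mathbb R}\frac{2\sin^2\gamma\,\rho(\lambda)\,d\lambda}{\cosh2\gamma\lambda-\cos\gamma},$$

and $X=\frac N{2\pi v_F}(H-Ne_\infty)+\frac1{12}$. The usual relation between $T$ and $H$ [15] reads

$$\partial_y\log t(iy)\big|_{y=1/2}=\frac{2\pi^2}N\Big(X-\frac1{12}\Big).\tag{1}$$

A *level* is a joint eigenvalue of these operators, counted with algebraic multiplicity. We use the same letters for operators and eigenvalues.

A *label* is a quadruple $(k,n,\mu,\bar\mu)$, where $k\in\frac N2+\mathbb Z$, $n\in\mathbb Z$, and $\mu,\bar\mu$ are partitions. Its weights are

$$h=\Delta_{n,k}+|\mu|,\qquad \bar h=\Delta_{n,-k}+|\bar\mu|,\qquad \Delta_{n,k}=\frac{(n+\phi/\pi-gk)^2}{4g}.$$

**Theorem 1.** *Let $N\to\infty$ with fixed parity, and let $K\in\mathbb R$ differ from $\operatorname{Re}(h+\bar h)$ for all labels. For large $N$, the levels with $\operatorname{Re}X\le K$ are in bijection with the labels with $\operatorname{Re}(h+\bar h)\le K$. Under this bijection,*

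$$S^z=k,\qquad U=(-1)^ne^{-2\pi i(h-\bar h)/N},\qquad H=Ne_\infty+\frac{2\pi v_F}N\Big(h+\bar h-\frac1{12}\Big)+o(1/N),$$

*and, locally uniformly for $|\operatorname{Im}z|\le\frac12$, with $\sigma=(-1)^n$,*

$$N\log\big(\sigma t(z)\big)\to-2\pi\big[(h-\tfrac1{24})e^{\pi z}+(\bar h-\tfrac1{24})e^{-\pi z}\big].\tag{2}$$

*These levels also exhaust the top of the transfer-matrix spectrum: for fixed $z_*$ with $|\operatorname{Im}z_*|<\frac12$, any sequence of levels with $|t(z_*)t(\bar z_*)|\ge1-O(1/N)$ has bounded $X$.*

For example, for even $N$ the low-lying energies of $\sum_j\mathbf S_j\cdot\mathbf S_{j+1}$ are

$$N(\tfrac14-\log2)+\frac{\pi^2}N\Big(h+\bar h-\frac1{12}\Big)+o(1/N),$$

where $(h,\bar h)$ runs over the spectrum of the $SU(2)_1$ Wess–Zumino–Witten model.

**Theorem 2 (torus).** *Let $\phi,\psi$ be real. Let $N\to\infty$ and $(N_2+iN_1)/N\to\tau$ with $\operatorname{Im}\tau>0$, the parities of $N$ and $N_1+N_2$ being fixed. Then*

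$$\operatorname{Tr}\big(t(0)^{N_1}U^{-N_2}e^{i\psi S^z}\big)\to\sum_{\rm labels}(-1)^{n(N_1+N_2)}e^{i\psi k}\,e^{2\pi i\tau(h-\frac1{24})-2\pi i\bar\tau(\bar h-\frac1{24})}.$$

For the affine Temperley–Lieb algebra we use the notation of [1]. Take $q=e^{i\pi g}$, so the loop weight is $2\cos\gamma\in(-2,2]$. Put

$$c=1-\frac{6(1-g)^2}g,\qquad h_{r,s}=\frac{(r-sg)^2-(1-g)^2}{4g}.$$

Let $\mathcal V_{r,s}$ be the Virasoro Verma module of weight $h_{r,s}$, and $K_{r,s}$ its simple quotient. We say that a lattice module *scales to* a Virasoro module if the low-lying joint spectrum of $H=N\cos\gamma-\sum e_j$ and $U=\Omega^{-1}$ behaves as in Theorem 1, with $(h-\frac1{24},\bar h-\frac1{24})$ running over the spectrum of $(L_0-\frac c{24},\bar L_0-\frac c{24})$.

**Theorem 3 (loop models).** *Every standard module $W_{k,e^{-i\phi}}$ scales to $\bigoplus_{n\in\mathbb Z}\mathcal V_{n+\phi/\pi,k}\otimes\mathcal V_{n+\phi/\pi,-k}$. If $g$ is irrational, $[\lambda,\bar\lambda]$ scales to $\bigoplus_{r\ge1}K_{r,\lambda}\otimes K_{r,\bar\lambda}$.*

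These are statements about spectra. We do not prove convergence of lattice Virasoro generators.

### Previous work

The free-fermion case $\gamma=\pi/2$ is classical. For other $\gamma$, the spectrum was derived in [5, 6] under assumptions on Bethe roots and on analyticity.

On the rigorous side, Yang and Yang [7] identified the ground state. Kozlowski [8] constructed and expanded a class of real particle–hole solutions of the Bethe equations. The top eigenvalue in each sector is analysed in [9]. Faulmann, Göhmann and Kozlowski [10] found the free-boson spectrum within a Bethe-ansatz part of the spectrum of the quantum transfer matrix, in nonzero field. These works treat specified families of states and do not exclude other low-lying ones.

In 2026, convergence of the six-vertex height function to the Gaussian free field was obtained in the plane [11, 12] and in simply connected domains [13]. Convergence of random-cluster interfaces was obtained in [14]. The torus is left open in [13], where the need for eigenvalue estimates is noted. To my knowledge, the complete low-lying spectrum was not known at any interacting value of $\gamma$.

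### Method

Unitarity of $R$ bounds every eigenvalue in a strip (§2). This yields the analyticity that is usually assumed (§§3–4). A multiplicative version of the dilogarithm argument of [5, 6] then determines $h,\bar h$ modulo integers (§5). For nonreal twist the allowed values are uniformly separated, so multiplicities can be carried from $\gamma=\pi/2$ by continuity (§6).

Continuation in $\gamma$ goes back to [7], and the quantum Wronskian is from [18]. Inner functions appear as infinite-volume spectral values in [12].

## 2. Exact relations and an a priori bound

Write $z=x+iy$ and $w=w(x)=\cosh\pi x$. In §§2–5, $(\gamma,\phi)$ may depend on $N$ within a compact subset of $[0,\pi)\times\mathbb C$. From now on $c,C$ denote positive constants independent of $N$.

Levels depend continuously on $\gamma$, so we may assume $\gamma>0$ while allowing $\gamma\to0$. Put $D=\pi/\gamma$ and $\delta=D-1$, and fix $\eta>0$ with $8\eta\le\min(1,\delta)$.

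We use three standard facts.

**Symmetries.** We have $T(z;\phi)^*=T(\bar z;\bar\phi)$. Spin reversal changes $(k,\phi)$ to $(-k,-\phi)$.

**Fusion** [16]. We have

$$T(z+\tfrac i2)T(z-\tfrac i2)=\big(s(z+i)s(z-i)\big)^N+s(z)^NT^{(1)}(z).$$

Here $T^{(1)}$ is the twisted trace, over a three-dimensional auxiliary space, of a product of $N$ local matrices. Up to diagonal unitary factors, each local matrix is a direct sum of blocks

$$s(z+i)\qquad\text{and}\qquad\begin{pmatrix}s(z)&d\\ d&s(z-i)\end{pmatrix},\qquad d^2=-2\cos\gamma .$$

**Baxter's equation.** For each level with $S^z=k=N/2-M$, there is a nonzero linear combination $Q$ of $e^{(M-2j)\gamma z}$, $0\le j\le M$, such that

$$T(z)Q(z)=(-1)^M\big[e^{i\phi}a^NQ(z-i)+e^{-i\phi}b^NQ(z+i)\big].\tag{3}$$

Indeed, Bethe vectors form a basis for generic parameters and inhomogeneities [17]. Normalising the coefficients of $Q$ and passing to a limit gives (3) in general.

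Let $P$ be the corresponding solution for $(-k,-\phi)$. Then

$$e^{i\phi}Q(z-\tfrac i2)P(z+\tfrac i2)-(-1)^Ne^{-i\phi}Q(z+\tfrac i2)P(z-\tfrac i2)=\text{const}\cdot s(z)^N.\tag{4}$$

To see this, call the left side $\mathcal W$. By (3), $s(z+i)^N\mathcal W(z)=s(z)^N\mathcal W(z+i)$. So $\mathcal W$ vanishes to order $N$ at $0$, and counting degrees gives (4).

If $\phi\notin\mathbb R$, the extreme coefficients in (4) cannot cancel. In that case $Q$ and $P$ have exactly $M$ and $N-M$ zeros modulo $iD$, and no two zeros of $Q$ differ by $i$, except possibly $\pm i/2$.

Define $Y(z)=t(z+\frac i2)t(z-\frac i2)-1$. It vanishes to order $N$ at $0$.

**Lemma 4.** *Every level satisfies $|t|\le2\cosh(\operatorname{Im}\phi)$ for $|y|\le\frac12$. With $d_0=\min(1,\delta)$, it also satisfies*

$$|Y(z)|\le C\,|\tanh(\pi z/2d_0)|^N\qquad(|y|\le d_0/2).$$

*Proof.* On $y=\frac12$, $R(z)$ is $|s(x+i)|=|\kappa(z)|$ times a unitary matrix. This gives the bound on $\|t\|$ there. Taking adjoints gives it on $y=-\frac12$. Since $t$ is bounded as $x\to\pm\infty$, the maximum principle applies.

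Each block of the fused matrix is $|s(z+i)|$ times a unitary on the line $y=\frac12$ if $\gamma\le\frac\pi2$, and on the line $y=-\frac\delta2$ if $\gamma\ge\frac\pi2$. On that line $|s(z)|=|s(z-i)|$, so $\|Y\|\le C$. Take adjoints again, and apply the maximum principle to $Y/\tanh^N(\pi z/2d_0)$. ∎

### Normalising $Q$

For $0<y<D$ set

$$\Phi(z)=\int_{\mathbb R}\rho(\lambda)\log\big(-is(z-\lambda)\big)d\lambda .$$

It continues analytically to $-\frac12<y<D+\frac12$ and to the half-planes $\pm x>0$. Let $p(z)=2\pi\int_0^z\rho$, so that $e^{ip(z)}=i\tanh\frac\pi2(z-\frac i2)$. A residue computation and the boundary values of the logarithm give

$$e^{\Phi(z)+\Phi(z+i)}=a(z),\qquad\Phi(z+iD)=\Phi(z)+ip(z),\qquad\kappa(z)=e^{\Phi(z+i)+\Phi(z+i\delta)}.$$

In particular, $t$ is holomorphic for $|y|<\frac12+d_0$. Put

$$f=Qe^{-N\Phi},\qquad\mathfrak e=(-1)^Me^{iNp},\qquad\mathfrak a(z)=e^{-2i\phi}\,\mathfrak e(z)\frac{f(z+i)}{f(z+i\delta)} .$$

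Then $f(z)=\mathfrak e(z)f(z+iD)$ and $\mathfrak e(z)\mathfrak e(z+i)=(-1)^N$. Equation (3) becomes

$$\begin{aligned}t(z)f(z)&=e^{i\phi}f(z+i\delta)\,(1+\mathfrak a(z)),\\ t(z)f(z+iD)&=e^{-i\phi}f(z+i)\,(1+1/\mathfrak a(z)).\end{aligned}\tag{5}$$

Hence

$$1+Y(z)=\big(1+\mathfrak a(z+\tfrac i2)\big)\big(1+1/\mathfrak a(z-\tfrac i2)\big).\tag{6}$$

Let $V(z)=\int\rho(\lambda)\log|s(z-\lambda)|\,d\lambda$ and $v=\log|Q|-NV$. The function $v$ is $iD$-periodic and equals $\log|f|$ for $0\le y\le D$. Since $\log|\mathfrak e|=-N\operatorname{artanh}(\sin(\pi y)/w)$,

$$\pm\log|\mathfrak a(z)|\le C+v(z\pm i)-v(z\mp i)-\frac{cN|y|}w\qquad(0\le\pm y\le\tfrac12+2\eta).\tag{7}$$

For $y>\delta$, this uses $f(z+i)=f(z-i\delta)/\mathfrak e(z-i\delta)$ and $\sin\pi y-\sin\pi(y-\delta)\ge c$. The case $y<-\delta$ is symmetric.

## 3. Low-lying levels

Consider a sequence of levels with $N\to\infty$ and $(\gamma,\phi)$ convergent. Call it *low-lying* if $\operatorname{Re}X\le C$, or if $|t(z_*)t(\bar z_*)|\ge1-C/N$ for a fixed $z_*$ in the strip $|y|<\frac12$. Constants may depend on the sequence, and we pass to subsequences freely.

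**Proposition 5.** *Along a subsequence, there are a sign $\sigma$ and numbers $h,\bar h\in\mathbb C$ such that $t=\sigma+O(w/N)$ for $|y|\le\frac12$, and (2) holds locally uniformly for $|y|\le\frac12+\frac\eta4$. In particular, $X\to h+\bar h$.*

*Proof.* Let $\epsilon$ be the least number $\ge1/N$ such that

$$|Y(z)|\le\epsilon^2|\sinh\pi z|^2\qquad(|y|\le\eta),$$

and put $\Lambda=N\epsilon$. By Lemma 4, $\epsilon\to0$, and $\Lambda$ is bounded if $\gamma\le\frac\pi2$. The *bulk* is the region $\epsilon w(x)\le c_0$, where the small constant $c_0$ will be decreased finitely many times.

**Step 1: $t=\sigma+O(\epsilon w)$ in the bulk, for $|y|\le\frac12+\frac\eta2$.**

Let $B_0(x)=\min(\epsilon^2\sinh^2\pi x,C)\ge|Y(x)|$. Let $\Psi_0$ be the bounded harmonic function on $|y|<\frac12$ equal to $B_0$ on both boundary lines. By the Poisson formula, both $\Psi_0(z_*)$ and the inward normal derivative of $\Psi_0$ at $i/2$ are $O(\epsilon)$.

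Consider $\Psi(z)=\Psi_0(z)-\log|t(z)t(\bar z)|$. By the Poisson–Jensen formula, $\Psi$ is the Poisson integral of $B_1=B_0-\log|1+Y|\ge0$, plus the Green potentials of the zeros $z_j$ of $t$ in the strip and of their conjugates.

We have $\Psi(i/2)=0$. By (1) and $Y'(0)=0$, the inward normal derivative of $\Psi$ there is $O(\epsilon)+4\pi^2\operatorname{Re}X/N$. So either this derivative or $\Psi(z_*)$ is at most $C\epsilon$. In both cases, positivity of all terms gives

$$\int_{\mathbb R}\frac{B_1}w\,dx+\sum_j\frac{\cos\pi y_j}{w(x_j)}\le C\epsilon.\tag{8}$$

Thus $t$ has no zero in the bulk with $|y|\le\frac12-\eta$. It has none in the bulk within $\eta$ of the boundary lines either, because $|Y|\le\frac12$ for $|y|\le\eta$.

For $z$ in the bulk, the sources at horizontal distance at least $1$ contribute $O(\epsilon w)$ to $\Psi(z)$. This follows from (8) and $e^{-\pi|x-x'|}\le Cw(x)/w(x')$. The nearer part of the boundary contributes $O(1)$. Hence $|t(z)t(\bar z)|\ge c$. By Lemma 4 and the definition of $Y$, we get $c\le|t|\le C$ in the bulk for $|y|\le\frac12+\eta$.

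There the function $\chi=t-1/t$ is bounded, and $\chi(z+\frac i2)+\chi(z-\frac i2)=O(\epsilon^2w^2)$ for $|y|\le\eta$. Apply Cauchy's formula with the antiperiodic kernel $\pi/\sinh\pi(z'-z)$ on the bulk part of the strips $|y\mp\eta|\le\frac12$. The horizontal sides together, and each vertical side, contribute $O(\epsilon w)$. So $\chi=O(\epsilon w)$, which proves Step 1.

In Steps 2 and 3 we assume $\lim\gamma>0$.

**Step 2: growth of $f$.** Let $m(x)=\max_yv(x+iy)$. In the bulk, (5) shows that restricting this maximum to $\eta\le y\le D-\eta$ changes it by $O(1)$. Call $\alpha\in\mathbb R$ *admissible* if $\alpha\delta+\operatorname{Re}\phi\in\frac\pi2+\pi\mathbb Z$.

We claim that some $R\ge1$ has the following property for large $N$. If $\alpha$ is admissible and $m(x)-\alpha x$ attains its maximum over $[x_1-R,x_1+R]$ at $x_1$, then $\epsilon w(x_1)\ge1/R$.

Otherwise, take counterexamples with $R\to\infty$. The functions $f(x_1+z)e^{-\alpha z-m(x_1)}$ have a nonzero bounded subsequential limit $F$ on the strip $0<y<D$. Near $x_1$ we have $t\to\sigma$, and $\mathfrak e\to0$ for $0<y<\eta$. So (5) gives $F(z+i\delta)=\vartheta F(z)$ with $\vartheta\in i\mathbb R\setminus\{0\}$. Every term in the Fourier expansion of such a function grows exponentially in one horizontal direction. Boundedness forces $F=0$, a contradiction.

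At such a maximum $x_1$ we also have

$$\alpha\le-\gamma k+C\Lambda\ \text{ if }x_1>0,\qquad\alpha\ge\gamma k-C\Lambda\ \text{ if }x_1<0.\tag{9}$$

Indeed, let $x_1>0$. By the claim, $N\int_{x_1-1}^\infty\rho=O(\Lambda)$. The function

$$v(z)+N\int_{x_1-1}^\infty\rho(\lambda)\log|1-e^{2\gamma(z-\lambda)}|\,d\lambda$$

is periodic and subharmonic for $x>x_1-1$. Its maximum over $y$ is therefore convex in $x$, with slope at most $-\gamma k+C\Lambda$. The added term is $O(\Lambda)$ for $x\le x_1$. So $\alpha\le m(x_1)-m(x_1-1)\le-\gamma k+C\Lambda$. The case $x_1<0$ is symmetric.

For fixed $N$, the function $m(x)+\gamma k|x|$ is bounded above. Take an admissible $\alpha$ with $|\alpha|\le\pi/\delta$. If $\gamma k>|\alpha|$, then $m-\alpha x$ has a global maximum, and (9) gives $k\le C\Lambda$. The same argument for $P$ gives $|k|\le C\Lambda$.

Now let $x_*$ be in the bulk, with $c_0<1/R$. Take an admissible $\alpha$ of size $C'\Lambda$, with $C'$ large. By the claim and (9), the maximum of $m-\alpha x$ on $[x_*,\infty)$ is attained in $[x_*,x_*+R]$. Arguing likewise on the left, we obtain

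$$m(x)\le m_*+C\Lambda(1+|x-x_*|)\quad(x\in\mathbb R),\qquad m_*=\max_{|x'-x_*|\le R}m(x').\tag{10}$$

**Step 3: $\Lambda$ is bounded.** On the rectangle $|x-x_*|<R+2$, $0<y<D$, the function $v-m_*$ is subharmonic and at most $C\Lambda$. It is at least $-C$ at a point a fixed distance from the boundary. The Riesz representation therefore gives

$$\iint_{|x-x_*|\le1,\ 0<y<D}|v-m_*|\le C\Lambda .$$

Insert (7) into (6), and apply the submean inequality for $\log|Y|$ on discs of radius $\eta$. This yields

$$\log|Y|\le-cN/w+C\Lambda\qquad\text{in the bulk, for }|y|\le\eta .$$

After decreasing $c_0$, we get $|Y|\le e^{-cN/2w}\le Cw^2/N^2$ there.

Suppose $\Lambda\to\infty$. Then $Y=o(\epsilon^2w^2)$ in the bulk. Since $Y$ is bounded for $|y|\le4\eta$, Vitali's theorem gives $Y\to0$ uniformly on $\{c_0\le\epsilon w\le C_1,\ |y|\le\eta\}$, for each fixed $C_1$. Where $\epsilon w\ge C_1$, we have $|Y|\le C\epsilon^2w^2/C_1^2$.

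Hence $\sup_{|y|\le\eta}|Y|/w^2=o(\epsilon^2)$. By the maximum principle near $0$, the same holds with $|\sinh\pi z|$ in place of $w$. This contradicts the definition of $\epsilon$.

**Conclusion.** In all cases $\epsilon=O(1/N)$. By Step 1, $N(\sigma t-1)$ has a subsequential limit that is $O(w)$. Since $NY\to0$ locally, this limit changes sign under $z\mapsto z+i$. It is therefore a linear combination of $e^{\pm\pi z}$, which is (2). Finally, (1) gives $X\to h+\bar h$. ∎

## 4. Regularity of $f$ at nonreal twist

**Proposition 6.** *Consider a low-lying sequence with $\lim\phi\notin\mathbb R$. Along a subsequence, $k$ is constant and there is $\nu\in\mathbb C$ with the following property. For each small $\eta'>0$, uniformly in $|x|\le2$, the function*

$$y\mapsto(f'/f)(x+iy)-\nu,\qquad\eta'\le y\le D-\eta',$$

*tends to $0$ in $L^\infty$ and in $L^2$, and its integral is bounded. If $\gamma\to0$, then $\nu=0$.*

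*Proof when $\lim\gamma>0$.* Since $\Lambda$ is bounded, so is $k$. By (10) with $x_*=0$, a multiple of $f$ converges to some $F\ne0$ with $|F|\le Ce^{C|x|}$. By (5), $F(z+i\delta)=\sigma e^{-i\phi}F(z)$. So $F$ is a finite sum of exponentials $e^{\nu z}$ with $\operatorname{Im}\nu=-\operatorname{Im}\phi/\delta$.

Likewise $P$ gives a finite sum $G\ne0$ of exponentials $e^{\nu'z}$ with $\operatorname{Im}\nu'=\operatorname{Im}\phi/\delta$. By (4),

$$e^{i\phi}F(z)G(z+i)-(-1)^Ne^{-i\phi}F(z+i)G(z)$$

is constant. A pair $(\nu,\nu')$ contributes the factor $e^{i\phi+i\nu'}-(-1)^Ne^{-i\phi+i\nu}$. This factor is nonzero, because its two terms have different moduli. So the exponents of largest real part sum to zero, and so do those of smallest real part. Hence $F$ is a single exponential. ∎

*Proof when $\gamma\to0$.* This case is needed only for the Heisenberg point. Define $L$ by $w(L)=cN$, with $c$ so small that $|t-\sigma|\le\frac12$ for $|x|\le L$, $|y|\le\frac12$. Write $\|y\|=\operatorname{dist}(y,D\mathbb Z)$, and put

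$$\tilde t(z)=(-1)^MT(z)e^{-N\Phi(z+i)-N\Phi(z-i)},\qquad t_2(z)=\mathfrak e(z-\tfrac i2)Y(z).$$

Then $\tilde t(z)=t(z)\mathfrak e(z-i)$ and $\tilde t(z+iD)=t(z)\mathfrak e(z)$, so

$$t_2(z)+\mathfrak e(z-\tfrac i2)=\tilde t(z+\tfrac i2)\,t(z-\tfrac i2)=\tilde t(z+iD-\tfrac i2)\,t(z+\tfrac i2).\tag{11}$$

By Lemma 4, $|t_2|\le C$ for $|y|\le\frac12$. Equation (3) gives

$$\tilde t(z)f(z)=e^{i\phi}f(z-i)+(-1)^Ne^{-i\phi}f(z+i).\tag{12}$$

In particular, $t_\infty:=\tilde t(+\infty)=e^{i\phi+i\gamma k}+(-1)^Ne^{-i\phi-i\gamma k}$.

**(a) $\tilde t$ is bounded.** The periodic function $\log|T(z)|-NV(z+i)-NV(z-i)$ equals $\log|t|$ for $|y|\le1$, and $\log|\tilde t|$ for $1\le y\le D-1$. It is at most $C$ on the rectangle $\mathcal R=\{|x|\le L,|y|\le1\}$, because $Y$ is bounded. Add to it

$$N\sum_\pm\int_{|\lambda|>L}\rho(\lambda)\log\left|\frac{s(z\pm i-\lambda)}{s(z-(L-1)\operatorname{sgn}\lambda)}\right|d\lambda .$$

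On the cylinder $\mathbb C/iD\mathbb Z$ outside $\mathcal R$, this term is $O(1)$, since $N\rho(\lambda)\le Ce^{-\pi(|\lambda|-L)}$. The sum is subharmonic there and bounded above at infinity.

By the maximum principle, $|\tilde t|\le C$ for $1\le y\le D-1$. Also $|t|\le C$ for $|x|\ge L$, $|y|\le\frac32$. By (11), $|t_2|\le C$ on $\mathcal R$.

**(b) $\tilde t$ is nearly constant.** Consider the boundary values $\tilde t(x+\frac{3i}2)$ and $\tilde t(x+iD-\frac{3i}2)$. Up to errors bounded in $L^1(dx)$, they equal $\sigma t_2(x\pm i)$ on $[-L,L]$, and a common constant times $t(x\pm\frac{3i}2)$ on each remaining half-line. By Cauchy's theorem, their difference has bounded integral over every interval.

Apply Cauchy's formula on $\frac32\le y\le D-\frac32$ with the periodic kernel $2\gamma/(1-e^{-2\gamma(z'-z)})$, and integrate that difference by parts. The derivative of the kernel has $L^1$ norm $O(1/\|y\|)$ on horizontal lines with $|\operatorname{Im}z'|\le\frac32$. We obtain

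$$|\tilde t(z)-t_\infty|\le C/\|y\|\qquad(2\le y\le D-2).$$

Now translate by any $x_N$ with $L-|x_N|\to\infty$. By (11), the limits of $\sigma t_2(z)$, $\tilde t(z+\frac i2)$ and $\tilde t(z+iD-\frac i2)$ agree on overlaps. They form a bounded entire function, which must equal $\lim t_\infty$.

Hence, for $R$ large and $|x|\le L-R$, the following are as small as we wish: $t-\sigma$ on $|y|\le\frac12$; $\sigma t_2-t_\infty$ on $|y|\le1$; and $\tilde t-t_\infty$ on $\frac32\le y\le D-\frac32$.

**(c) Ratios of $f$.** Let $F=f$ for $\frac12\le y<D-\frac12$, extended by $F(z+i\delta)=\sigma e^{-i\phi}F(z)$. Eliminating $f(z)$ between (5) and (12) gives, for $|y|<\frac12$,

$$\begin{aligned}t_2(z+\tfrac i2)F(z+i)&=\sigma e^{i\phi}F(z)+(-1)^Ne^{-i\phi}t(z)F(z+2i),\\ t_2(z-\tfrac i2)F(z)&=e^{i\phi}t(z)F(z-i)+(-1)^N\sigma e^{-i\phi}F(z+i).\end{aligned}$$

Consider the $i\delta$-periodic function $r(z)=F(z+i)/F(z)$ for $|x|\le L-R$. By these relations and (12), $r(z)$ is obtained from $r(z-i)$ by a Möbius map uniformly close to

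$$r\mapsto r_1+r_2-r_1r_2/r,\qquad r_1=e^{-i\gamma k},\quad r_2=(-1)^Ne^{2i\phi+i\gamma k}.$$

Here $|r_2/r_1|$ stays away from $1$. Take small disjoint closed discs around $r_1$ and $r_2$. An orbit starting outside both discs enters the attracting one and stays there. By Poincaré recurrence for $y\mapsto y+1\bmod\delta$, the function $r$ lies in the two discs almost everywhere. By continuity, this holds throughout each strip on which $r$ is meromorphic.

It follows from (4) that $f$ has no zero with $\frac12\le y\le D-\frac12$ and $|x|\le L-R$. It also follows that $\mathfrak a=\sigma e^{-i\phi}\mathfrak e\,r=e^{iNp+\psi}$ for $|y|<\frac12$, $|x|\le L-R$, with $\psi$ bounded and holomorphic.

**(d) Counting zeros.** By (5), the zeros of $Q$ with $|x|\le L-R$ are the solutions of $Np-i\psi\in\pi+2\pi\mathbb Z$. Near the real axis $N|p'|\asymp N/w$, which is large if we enlarge $R$. By Rouché's theorem, these zeros correspond bijectively to consecutive real intervals of $N\rho\,d\lambda$-mass one, apart from $O(1)$ exceptions at the two ends. Each zero lies within $O(w/N)$ of its interval.

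This accounts for $N/2-O(1)$ zeros of $Q$, and likewise of $P$. Since $QP$ has $N$ zeros, $k$ is bounded and only $O(1)$ zeros remain.

Now compare each zero with its interval in

$$\frac{f'}f(z)=\sum_j\gamma\coth\gamma(z-z_j)-N\int\rho(\lambda)\,\gamma\coth\gamma(z-\lambda)\,d\lambda .$$

For bounded $x$, the matched terms total $O(1/\|y\|)$. The unmatched terms have bounded mass, at horizontal distance tending to infinity. They tend to zero in $L^\infty(dy)$ and $L^2(dy)$.

The same comparison bounds the integral over $[\eta',D-\eta']$. Indeed, the integrated kernel is bounded, and its $\lambda$-derivative near the real axis is $O((1+|x-\lambda|)^{-2})$.

Finally, by (5), the limits of $(f'/f)(z)$ on $y>0$ and of $(f'/f)(z+i\delta)$ on $y<1$ agree on the overlap. They form a bounded entire function that vanishes as $|y|\to\infty$, so they are zero. Dominated convergence completes the proof. ∎

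## 5. Quantisation of the weights

**Proposition 7.** *In the situation of Propositions 5 and 6, there is $n\in\mathbb Z$ such that $\sigma=(-1)^n$, $h\in\Delta_{n,k}+\mathbb Z$ and $\bar h\in\Delta_{n,-k}+\mathbb Z$, at the limiting values of $\gamma$ and $\phi$.*

*Proof.* Near $z=1$, Proposition 6 gives $\mathfrak a=e^{iNp+\psi}$ with $\psi$ bounded and $\psi'\to0$. Choose $z_0=1+O(1/N)$ with $\mathfrak a(z_0)=1$. Using (7) as well, we get

$$|\mathfrak a(z_0+iu)|^{\pm1}\le e^{-cN|u|}\quad(0\le\pm u\le\tfrac12),\qquad\mathfrak a\Big(z_0+\frac{iu}{Np'(1)}\Big)\to e^{-u}.\tag{13}$$

The derivatives of $\mathfrak a^{\pm1}$ on these segments are $O(Ne^{-cN|u|})$.

By (5) and Proposition 6, $f$ has no zero on the line $z_0+i\mathbb R$. Let $\ell$ be a continuous logarithm of $f$ on this line. We write $\int_\alpha^\beta$ for $\int_{z_0+i\alpha}^{z_0+i\beta}dz$, and a subscript $u$ on a function for its value at $z_0+iu$.

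Let $z_1,\dots,z_J$ be the zeros of $Q$ to the right of the line, modulo $iD$. Write

$$\ell=F+G,\qquad G(z)=\sum_{j=1}^J\log\big(1-e^{2\gamma(z-z_j)}\big).$$

Then $G$ is $iD$-periodic. The function $F$ is holomorphic to the right of the line, with $F'\to-\gamma(k+2J)$ at infinity. Consequently

$$W(z):=\ell(z+iD)-\ell(z)=\omega+E(z),\qquad\omega=-i\pi(k+2J),$$

where

$$E(z)=-N\log\tanh\tfrac\pi2(z-\tfrac i2)=2N\sum_{j\ge1\text{ odd}}\frac{i^j}je^{-j\pi z}.$$

Note that $W(z)+W(z+i)=2\omega$.

Put $\nabla\ell(z)=\ell(z+i)-\ell(z-i)$. This function is $iD$-periodic, and $\mathfrak a=e^{\nabla\ell-2i(\phi+\pi k)}$. We evaluate

$$I=\int_0^D\nabla\ell\;\ell'+\int_{-1}^1\ell\,W'$$

in two ways.

**Global evaluation.** Substitute $\ell=F+G$.

The part involving only $F$ has zero derivative with respect to $z_0$, because $W'(z\pm i)=-W'(z)$. Moving $z_0$ to $+\infty$ shows that it equals $-2\pi\gamma(k+2J)^2$.

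The term $\int_0^D\nabla G\,G'$ vanishes, as one sees by moving the line to $-\infty$.

Shifting variables and integrating by parts gives $\int_0^D\nabla G\,F'+\int_{-1}^1GW'=\int_0^D\nabla F\,G'$. By the residue theorem, the mixed terms therefore total

$$2\int_0^D\nabla F\,G'=8\pi\gamma J(k+2J)-4\pi i\sum_j\nabla F(z_j).$$

By (3) and (4), $\mathfrak a(z_j)=-1$ for every $j$. Multiply these equations, and use

$$\prod_{j,l}\frac{1-e^{2\gamma(z_j-z_l+i)}}{1-e^{2\gamma(z_j-z_l-i)}}=(-1)^Je^{2i\gamma J^2}.$$

This gives $\sum_j\nabla F(z_j)\equiv2iJ(\phi+\pi k)-2i\gamma J^2$ modulo $2\pi i$. Hence

$$I\in-2\pi\gamma k^2+8\pi J(\phi+\pi k)+8\pi^2\mathbb Z.\tag{14}$$

**Local evaluation.** Let $\hat\ell$ be the periodic extension of the restriction of $\ell$ to $0\le u<D$. Put

$$I_0=\int_0^D\nabla\hat\ell\;\ell',\qquad r(z)=\ell(z)-\ell(z+i\delta).$$

Using $W$ to bring all arguments into $0\le u\le D$, we find

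$$\int_0^D\nabla\ell\;\ell'=I_0+\int_0^1(2\omega\ell'-Wr'),\qquad\int_{-1}^1\ell\,W'=\int_0^1(r+2\omega-W)W' .$$

Since $W_1=2\omega-W_0$ and $\ell_1-\ell_0-W_0=r_1$, integration by parts gives

$$I=I_0+2\omega^2+4\omega r_1-W_0(r_0+r_1)-2\int_0^1Wr'.\tag{15}$$

Take the principal logarithms $A=\log(1+\mathfrak a)$ for $u\ge0$, $B=\log(1+1/\mathfrak a)$ for $u\le0$, and $\xi=\log(\sigma t)$. By (5),

$$\begin{aligned}r(z)&=i\theta+A(z)-\xi(z)&&(0\le u\le\tfrac12),\\ r(z+i)&=i\theta-B(z)+\xi(z)&&(-\tfrac12\le u\le0).\end{aligned}\tag{16}$$

Here $\theta=\phi+\pi n$ with $(-1)^n=\sigma$. The constant is the same in both lines by continuity at $u=\frac12$. By Proposition 6, $n$ is bounded, so we may take it constant. If $\lim\gamma>0$, the same proposition gives $\theta=-\nu\delta+o(1)$.

From (16), $r_0+r_1=2i\theta$ and $r_1=i\theta-\log2+\xi_0$. Also $\ell'=A'+\nu+o(1)$ near $u=0$, so $\ell_1-\ell_0=i\nu-\log2+o(1)$. Whether or not $\gamma\to0$, it follows that

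$$W_0=i\nu-i\theta+o(1)=-i\theta/g+o(1).$$

Next we show $I_0\to0$. The function $\nabla\hat\ell$ has mean zero, so we may replace $\ell'$ by $\ell'-\nu$. Up to a term tending to zero in $L^2$, the function $\ell'-\nu$ consists of $A'$ near $u=0$ and $B'(z-iD)$ near $u=D$. By (13), these have bounded $L^1$ norm and concentrate at the same point of the circle, with opposite masses $\mp\log2$. The function $\nabla\hat\ell$ is bounded in $L^2$ and $L^\infty$, and is uniformly Lipschitz near that point. So $I_0\to0$.

The quantities $A_{1/2}$, $B_{-1/2}$ and $\xi_{1/2}+\xi_{-1/2}$ are exponentially small, while $\omega=O(N)$. Hence (16) gives

$$\int_0^1Wr'=\int_0^{1/2}WA'+\int_{-1/2}^0WB'-\int_{-1/2}^{1/2}E\xi'+2\omega(r_1-i\theta)+o(1).$$

In the first two integrals the contributions of $W_0$ cancel, and $W-W_0=-iN(p-p_0)$. By (13) and dominated convergence, their sum tends to

$$-2\int_0^\infty\log(1+e^{-u})\,du=-\pi^2/6 .$$

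By (2) and the series for $E$, the third integral tends to $4\pi^2(h-\frac1{24})$. Substituting in (15), we get

$$I=2\omega^2+4i\omega\theta-2\theta^2/g+8\pi^2h+o(1).\tag{17}$$

**Comparison.** Since $2k\in\mathbb Z$, the terms involving $J$ in (14) and (17) agree modulo $8\pi^2$. What remains is

$$8\pi^2h\equiv\frac2g(\theta-\pi gk)^2+o(1)\pmod{8\pi^2}.$$

Thus $h\in\Delta_{n,k}+\mathbb Z$.

Finally, $T(-z)$ and $Q(-z)$ satisfy (3) with twist $-\phi$. This reflection exchanges $h$ and $\bar h$, and replaces $f(z)$ by $(-1)^Mf(iD-z)$. It replaces $\theta$ by $-\theta$, because $f$ has no zeros with $|x|\le2$ and $\eta\le y\le D-\eta$. The same argument then gives $\bar h\in\Delta_{n,-k}+\mathbb Z$. ∎

## 6. Proof of Theorem 1

The last assertion of the theorem is contained in Proposition 5.

**Nonreal twist.** Fix $\phi\notin\mathbb R$ and a compact interval $\mathcal I\subset[0,\pi)$ containing $\pi/2$ and the given $\gamma$. Attach to each level the point

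$$\Big(S^z,\ X,\ \tfrac{iN}{4\pi}(U^2-1)\Big)\in\mathbb C^3 .$$

For $k\in\frac N2+\mathbb Z$ and $n,j,\bar j\in\mathbb Z$, define a *target*

$$(k,\ h+\bar h,\ h-\bar h),\qquad h=\Delta_{n,k}+j,\quad\bar h=\Delta_{n,-k}+\bar j .$$

Targets move continuously with $\gamma$. Since

$$\operatorname{Im}(h+\bar h)=\frac{(n+\operatorname{Re}\phi/\pi)\operatorname{Im}\phi}{\pi g},$$

distinct targets are at distance at least $d_1=\min(1,|\operatorname{Im}\phi|/\pi)$.

Propositions 5 and 7 apply to arbitrary sequences of parameters. So, for each $K$ and uniformly in $\gamma\in\mathcal I$, every level with $\operatorname{Re}X\le K$ lies within $o(1)$ of one of finitely many targets.

Fix a target. For large $N$ and all $\gamma\in\mathcal I$, no level lies at distance exactly $d_1/2$ from it. Levels move continuously with $\gamma$. Hence the number of levels within $d_1/2$ of the target is independent of $\gamma$, and we may compute it at $\gamma=\pi/2$.

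There the Jordan–Wigner transformation identifies the levels with sets of $M$ distinct momenta modulo $2\pi$, satisfying $e^{iNp_l}=(-1)^{M-1}e^{2i\phi}$. One has

$$H=-2\sum_l\cos p_l,\qquad U=e^{i\phi-i\sum_lp_l},\qquad e_\infty=-2/\pi,\qquad v_F=2 .$$

Each set with bounded $\operatorname{Re}X$ arises uniquely as follows. Start from the block

$$p_l=\frac{2\pi}N\Big(l+n+\frac\phi\pi\Big),\qquad l=-\tfrac{M-1}2,\dots,\tfrac{M-1}2,$$

and move the particles at its right and left ends outwards by the parts of $\mu$ and $\bar\mu$. Summing the cosines gives

$$X\to(n+\phi/\pi)^2+k^2/4+|\mu|+|\bar\mu|=h+\bar h,\qquad U=(-1)^ne^{-2\pi i(h-\bar h)/N}.$$

So the multiplicity of a target is the number of pairs of partitions with $|\mu|=j$ and $|\bar\mu|=\bar j$. In particular, it is zero if $j$ or $\bar j$ is negative.

This proves the theorem for nonreal $\phi$. The formula for $U$ is exact because $U^N=e^{2ik\phi}$.

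**Real twist.** Let $\phi_0\in\mathbb R$. A diagonal conjugation spreads the twist uniformly, giving hopping amplitudes $e^{\mp2i\phi/N}$ and $U=e^{2ik\phi/N}U_0$, where $U_0$ is the ordinary translation. Call the joint eigenspaces of $S^z$ and $U_0$ *sectors*. A label belongs to the sector

$$S^z=k,\qquad U_0=(-1)^ne^{2\pi i(nk-|\mu|+|\bar\mu|)/N},$$

which does not depend on $\phi$.

Take any sequence of sectors. Along a subsequence, each label is eventually inside or eventually outside the sector. Let $\Sigma_m^N(\phi)$ be the sum of the $m$ smallest real parts of eigenvalues of $X$ in the sector. For nonreal $\phi$, it converges to the corresponding sum $\Sigma_m(\phi)$ over labels. The function $\Sigma_m$ is continuous, or identically $+\infty$ if there are fewer than $m$ labels.

The function $-\Sigma_m^N$ is the logarithm of the spectral radius of $\bigwedge^me^{-X}$. It is therefore subharmonic in $\phi$, by Vesentini's theorem [19]. By Proposition 5, it is locally bounded above, uniformly in $N$. The submean inequality and Fatou's lemma on shrinking circles give

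$$\liminf_N\Sigma_m^N(\phi_0)\ge\Sigma_m(\phi_0).$$

Conversely, for small real $u$, the Hermitian part of $X(\phi_0+iu)$ is $X(\phi_0)+O(u^2)$ in norm, uniformly in $N$. Taking traces on invariant subspaces and using the variational principle gives

$$\Sigma_m^N(\phi_0)\le\Sigma_m^N(\phi_0+iu)+Cmu^2 .$$

Let $N\to\infty$ and then $u\to0$. We obtain $\Sigma_m^N(\phi_0)\to\Sigma_m(\phi_0)$ for every $m$.

The sequence of sectors was arbitrary, so the joint spectrum of $(S^z,U,X)$ is as stated. Finally, $U$ and $X$ determine $\sigma,h,\bar h$ in Proposition 5, which gives (2). ∎

## 7. Proofs of Theorems 2 and 3

**Proof of Theorem 2.** By Theorem 1, it suffices to bound the contribution of the high levels. We exchange the two directions of the torus, following an idea of Hartman, Keller and Stoica [20].

Let $Z(N,N')=\operatorname{Tr}t(0)^{N'}$ for the chain of length $N$ at $\phi=0$. This is a normalised torus partition function, so it is symmetric in $N$ and $N'$. For real $\phi$, the matrix $t(0)$ is Hermitian, and the twist only inserts phases into positive weights. Hence, for even $N'$,

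$$\sum_{\rm levels}|t(0)|^{N'}\le Z(N,N').$$

By Theorem 1, all levels satisfy $|t(0)|\le e^{C/N}$. For each $K$, only boundedly many satisfy $|t(0)|\ge e^{-K/N}$. Take $N'=2\lfloor N/4\rfloor$. Using the symmetry and $\|t(0)\|\le2$, we get

$$Z(N,2N)\le C_K+e^{-K}Z(N,N')\le C_K+8e^{-K}Z(N',2N').$$

With $e^K=16$, induction shows that $Z(N,2N)$ is bounded.

Now fix $0<\vartheta<\frac12\min(1,\operatorname{Im}\tau)$, and take an even $N'\sim\vartheta N$. Then

$$Z(N,N')=Z(N',N)\le e^{CN/N'}Z(N',2N')\le C_\vartheta .$$

The levels with $|t(0)|<e^{-K/N}$ therefore contribute at most $C_\vartheta e^{-K\operatorname{Im}\tau/2}$ to the trace in Theorem 2. Let $N\to\infty$ and then $K\to\infty$. ∎

**Proof of Theorem 3.** The affine Temperley–Lieb algebra acts on the subspace $S^z=k$ by $\Omega=U^{-1}$ and

$$e_j=\sigma_j^+\sigma_{j+1}^-+\sigma_j^-\sigma_{j+1}^++\tfrac{\cos\gamma}2(1-\sigma_j^z\sigma_{j+1}^z)+\tfrac{i\sin\gamma}2(\sigma_j^z-\sigma_{j+1}^z).$$

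Then $H=N\cos\gamma-\sum e_j$. For generic parameters this module is isomorphic to $W_{k,e^{-i\phi}}(N)$ [21]. By continuity, every element has the same characteristic polynomial on the two modules for all parameters. Since

$$h_{n+\phi/\pi,k}-\frac c{24}=\Delta_{n,k}-\frac1{24},$$

where $c$ is the central charge, the first assertion follows from Theorem 1.

For irrational $g$, we have $[\lambda,\bar\lambda]=W_{k,-q^l}/W_{l,-q^k}$ with $k=\frac{\lambda-\bar\lambda}2$ and $l=\frac{\lambda+\bar\lambda}2$ [1, 22]. Let $\chi_{r,s}$ be the character of $\mathcal V_{r,s}$. Apply the first assertion with $\phi=-\pi(1+gl)$ and with $\phi=-\pi(1+gk)$, and put $r=n-1$. The limiting spectrum of the quotient has generating function

$$\sum_{r\in\mathbb Z}\chi_{r,\lambda}\big(\bar\chi_{r,\bar\lambda}-\bar\chi_{r,-\bar\lambda}\big)=\sum_{r\ge1}\big(\chi_{r,\lambda}-\chi_{r,-\lambda}\big)\big(\bar\chi_{r,\bar\lambda}-\bar\chi_{r,-\bar\lambda}\big),$$

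where we used $\chi_{-r,s}=\chi_{r,-s}$. For irrational $g$, the difference $\chi_{r,s}-\chi_{r,-s}$ is the character of $K_{r,s}$. ∎
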